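# The minimalist conjecture for quadratic twists of abelian varieties over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a simple abelian variety over a number field $F$, and put $D=\operatorname{End}_F(A)\otimes\mathbb Q$. We prove that 100% of the quadratic twists of $A$ have rank $0$, unless $D$ is a totally real field, in which case 100% have rank $0$ or $[D:\mathbb Q]$. In particular, for every elliptic curve over every number field, 100% of the twists have rank at most one. We deduce this from a theorem on $2$-adic Galois representations that has no hypothesis on the residual representation. The same theorem proves the density-one form of Chowla's non-vanishing conjecture over every global function field of odd characteristic.

## 1. Introduction

Let $F$ be a global field of characteristic not $2$. The height of a quadratic character $\chi$ of $G_F$ is the product of the norms of the finite primes at which it ramifies. There are $\asymp X$ characters of height at most $X$. A statement holds for *almost all* $\chi$ if it fails for $o(X)$ of them.

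### 1.1. Previous results

The minimalist conjecture, which goes back to Goldfeld, predicts that almost all quadratic twists of an abelian variety have the smallest rank that parity allows.

Smith [S1, S2] proved its $2^\infty$-Selmer version under hypotheses on the Galois module $A[4]$. These exclude nontrivial cofavored submodules, extra automorphisms commuting with the connecting maps, and universal Selmer elements. In [S3] he treated all elliptic curves over $\mathbb Q$, and remarked that the argument extends to fields that contain no imaginary quadratic field and in which $-1$ is not a sum of two squares. He left open the curves with extra automorphisms of this kind and those with complex multiplication over the base field. For analytic ranks over $\mathbb Q$, see [O, BT]. For an arbitrary abelian variety, the rank in the twist family is known to have bounded moments [S2, Theorem 1.1].

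Over $\mathbb F_q(T)$ with $q$ odd, it is conjectured that $L(s,\chi_f)\ne0$ for 100% of squarefree polynomials $f$, for each fixed $s$ on the critical line [KPS, Conjecture 1]. Koymans, Pagano and Shusterman [KPS] proved this, with an error term, when $s=\frac12$, $q\equiv1\pmod 8$ and $\deg f$ is odd.

### 1.2. New results

**Theorem 1.** Let $A$ be a simple abelian variety over a number field $F$. Let $e$ be the degree of the centre of $D=\operatorname{End}_F(A)\otimes\mathbb Q$. For almost all $\chi$, the corank of $\operatorname{Sel}_{2^\infty}(A^\chi/F)$ is

- at most $e$ if $D$ has Albert type I;
- at most $2e$ if $D$ has type II;
- zero if $D$ has type III or IV.

Consequently, for almost all $\chi$, the rank of $A^\chi(F)$ is $0$ or $e$ in type I, and is $0$ otherwise.

Thus the corank is almost always at most $1$ whenever $\operatorname{End}_F(A)=\mathbb Z$. It is almost always $0$ for an elliptic curve with complex multiplication over $F$. For elliptic curves the parity of the corank is given by local terms [KMR], so Theorem 1 determines the corank of almost every twist.

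**Theorem 2.** Let $W$ be an absolutely irreducible representation of $G_F$ over a finite extension of $\mathbb Q_2$, ramified at finitely many places and de Rham at any places above $2$. Write $h(W,\chi)=\dim H^1_f(F,W\otimes\chi)$. For almost all $\chi$:

1. $h(W,\chi)=0$ if there is a symmetric isomorphism $W\cong W^*(1)$;
2. $h(W,\chi)\le1$ if there is an alternating one;
3. $h(W,\chi)\,h(W^*(1),\chi)=0$ if $W\not\cong W^*(1)$.

**Theorem 3.** Let $F$ be a global function field of odd characteristic, and fix $s$ with $\operatorname{Re}s=\frac12$. Then $L(s,\chi)\neq0$ for almost all $\chi$. In particular, [KPS, Conjecture 1] holds.

These results are unconditional. We do not obtain a rate of convergence or the distribution of the finite Selmer groups.

All three follow from one statement. Let $S_0$ be a finite nonempty set of places containing those above $2\infty$. Let $V$ be a $\mathbb Q_2$-representation of $G_F$ unramified outside $S_0$. For each $v\in S_0$ and each local character $\chi_v$ of order at most $2$, fix a subspace $L_v\subset H^1(F_v,V\otimes\chi_v)$. Let $\operatorname{Sel}(V,\chi)\subset H^1(F,V\otimes\chi)$ consist of the classes that lie in $L_v$ for $v\in S_0$ and are unramified elsewhere.

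**Main Theorem.** Suppose that $V$ is semisimple and has a nonzero symmetric equivariant pairing $B:V\times V\to\mathbb Q_2(1)$. Suppose that each $L_v$ is stable under $\operatorname{End}_{G_F}(V)$ and isotropic for the cup product defined by $B$. Then, for almost all $\chi$, every class in $\operatorname{Sel}(V,\chi)$ comes from a proper subrepresentation of $V$.

### 1.3. Method

We start from the key idea of Koymans and Pagano [KP], which originates with Smith. Cocycles for the twists in a cube of characters are related, and the sum of the associated pairings over the cube is a Frobenius symbol. As in [KP], we also choose non-canonical data at each prime at random.

Our main new tool is such a reflection principle for the *self-pairing* of a cocycle in an arbitrary lattice with a symmetric form (Proposition 5.1). Its only nondegeneracy hypothesis is that the form is nonzero modulo $2$ on the values of the cocycle. This can always be arranged by using the lattice spanned by those values, which is why no residual hypothesis is needed. A different principle for self-pairings, for a module of rank one, appears in [KPS].

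Repeated Cauchy–Schwarz was brought into this subject by Koymans and Smith [KS] and is also used in [KPS]. The proof of Lemma 2.2 combines Artin induction with high moments, as in [LS].

## 2. Preliminaries

### 2.1. Twists and Galois groups

Enlarge $S_0$, using unramified local conditions, so that the ring of $S_0$-integers is principal. The words *prime* and *ideal* now refer to this ring. For each prime $p$, let $\chi_p$ be the character attached to the square root of a fixed generator of $p$. For a squarefree ideal $\mathfrak d$, put $\chi_{\mathfrak d}=\prod_{p\mid\mathfrak d}\chi_p$. After replacing $V$ by finitely many twists, it suffices to treat the characters $\chi_{\mathfrak d}$, ordered by $N\mathfrak d$.

Let $K$ be the field cut out by the reduction modulo $2$ of some stable lattice in $V$. Let $\Gamma$ be the Galois group over $F$ of the maximal pro-$2$ extension of $K$. All our representations and $1$-cocycles factor through $\Gamma$. Let $\Gamma_{\mathfrak a}$ be its largest quotient unramified outside $S_0$ and the primes dividing $\mathfrak a$.

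For $v\in S_0$, let $G_v$ be the local Galois group. For a prime $p$, let $G_p$ be the local Galois group modulo the prime-to-$2$ part of inertia:
$$G_p=\langle\tau_p\rangle\rtimes\langle\sigma_p\rangle\cong\mathbb Z_2\rtimes\hat{\mathbb Z},\qquad \sigma_p\tau_p\sigma_p^{-1}=\tau_p^{Np}.$$
These groups map to $\Gamma$, canonically up to conjugation.

**Lemma 2.1.** There are $\gamma_1,\dots,\gamma_{n_0}\in\Gamma$ such that every $\Gamma_{\mathfrak a}$ is topologically generated by the $\gamma_i$ and the $\tau_p$ with $p\mid\mathfrak a$.

*Proof.* The group $\Gamma_{(1)}$ has an open pro-$2$ subgroup with finite $H^1(-,\mathbb F_2)$, so it is finitely generated. Let the $\gamma_i$ lift its generators. Let $H\subset\Gamma_{\mathfrak a}$ be the closed subgroup generated by the listed elements, and let $P$ be the image of $G_K$ in $\Gamma_{\mathfrak a}$.

Modulo the Frattini subgroup of $P$, the normal closure of the $\tau_p$ is abelian, and together with $H$ it generates the whole group. It is therefore generated by $H$-conjugates of the $\tau_p$. So $H$ surjects onto this quotient. Hence $H\supset P$, and $H=\Gamma_{\mathfrak a}$. ∎

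### 2.2. Chebotarev on average

**Lemma 2.2.** The maps $G_p\to\Gamma$ can be chosen so that the following holds. Given $n,A\ge1$ and $0<\delta<1$, there is $\gamma>0$ with this property for all large $X$. Let $N\mathfrak a\le X^A$ and $X^\delta\le Y\le X^A$. Then, for all but at most $X^{\delta/2}$ primes $p\nmid\mathfrak a$ of norm at most $X^A$,
$$\Big|\sum_{NP\le Y}f(\sigma_P)\Big|\le YX^{-\gamma}$$
whenever $G$ is a quotient of $\Gamma_{\mathfrak ap}$ of order at most $n$, and $f:G\to\mu_4(\mathbb C)$ satisfies $f(cg)=-f(g)$ for some central element $c$ in the normal closure of $\tau_p$.

*Proof.* Conjugate the maps $G_P\to\Gamma$ by independent Haar-random elements. Let $f^\natural$ be the average of $f$ under conjugation. By Lemma 2.1, only $Y^{O(1)}$ functions $f$ are relevant for a given $Y$. By Hoeffding's inequality and Borel–Cantelli, almost surely
$$\Big|\sum_{NP\le Y}(f-f^\natural)(\sigma_P)\Big|\le Y^{2/3}$$
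for all of them, once $Y$ is large in terms of $n$ and $A/\delta$. Fix such a choice, and take $\gamma<\delta/4$.

The class functions that change sign under $c$ are spanned by the characters of the representations $\operatorname{Ind}_H^G\psi$, where $c\in H$ and $\psi$ is linear with $\psi(c)=-1$. Indeed, such a function orthogonal to all these characters vanishes on every subgroup $\langle g,c\rangle$. So each exceptional $p$ has a monomial representation $\rho_p$ with $\rho_p(c)=-1$ and
$$\Big|\sum_{NP\le Y}\lambda_p(P)\Big|\gg YX^{-\gamma}.$$
Here $\lambda_p(P)=\operatorname{tr}\rho_p(\sigma_P)$, except that we put $\lambda_p(P)=0$ if $P\mid\mathfrak ap$ or $NP\le16n^4$.

In a function field, $\rho_p$ has no geometric invariants and has conductor of degree $O(\log X)$. Weil's bound shows that there are no exceptional primes.

In a number field, extend $\lambda_p$ completely multiplicatively. If $p\ne p'$, then $\rho_{p'}$ is unramified at $p$, so the element $c$ belonging to $p$ acts as $-1$ on $\rho_p\otimes\bar\rho_{p'}$. By Mackey's formula, the $L$-function of this tensor product is a product of entire Hecke $L$-functions of bounded degree and conductor $X^{O(1)}$. It differs from $\sum\lambda_p\bar\lambda_{p'}(\mathfrak n)N\mathfrak n^{-s}$ by a factor that is holomorphic and $X^{O(1)}$ on $\operatorname{Re}s\ge3/4$. The convexity bound gives
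$$\sum_{\mathfrak n}\lambda_p\bar\lambda_{p'}(\mathfrak n)e^{-N\mathfrak n/Z}\ll Z^{3/4}X^{A'}$$
for a constant $A'$. For $p=p'$ the sum is $O_\epsilon(Z^{1+\epsilon})$.

Suppose there are $t>X^{\delta/2}$ exceptional primes. Raise their prime sums to the $k$-th power, put $Z=Y^k$, sum over $p$ with suitable phases, and apply Cauchy–Schwarz in $\mathfrak n$. This gives
$$t^2Z^2X^{-2\gamma k}\ll_{k,\epsilon} Z\big(tZ^{1+\epsilon}+t^2Z^{3/4}X^{A'}\big).$$
Choose $k$ with $\delta k/4\ge A'+\delta$, and put $\epsilon=\delta/(4Ak)$. Then $X^{-2\gamma k}\ll X^{-\delta/4}$, which is false if $\gamma<\delta/(8k)$. ∎

### 2.3. Integration of cochains

Cochains are continuous and normalized. Fix $m\ge4$ and identify $\mathbb Z_2(1)$ with $\mathbb Z_2$ as a group. For a $2$-cochain $c$ on $G_p$ with values in $\mathbb Z/2^{m+2}(1)$, put
$$\int_pc=c(\sigma,\tau)-c(\tau^{Np},\sigma)-\sum_{i=1}^{Np-1}c(\tau^i,\tau),\tag{2.1}$$
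where $\sigma=\sigma_p$ and $\tau=\tau_p$.

Substitution shows that $\int_p$ kills coboundaries and cochains factoring through $G_p/\langle\tau\rangle$. It takes a unit value on the cup product of the unramified character $\sigma\mapsto1$ with the Kummer cocycle of a uniformizer. After replacing $\tau_p$ by a unit power, it therefore equals $\operatorname{inv}_p$ on cocycles.

For $v\in S_0$, let $\int_v$ be any linear extension of $\operatorname{inv}_v$ from $2$-cocycles to $2$-cochains. One exists because $\mathbb Z/2^{m+2}$ is self-injective. By self-injectivity and the reciprocity law, there is also a linear functional $\int$ on the $3$-cochains of $\Gamma$ such that
$$\int dc=\sum_{\text{all }v}\int_vc\tag{2.2}$$
for every $2$-cochain $c$. All integrals take values in $\mathbb Z/2^{m+2}$. We write $\mathbf e(x)=\exp(2\pi ix/2^{m+2})$.

## 3. Selmer cocycles and their self-pairing

In §§3–6, $M$ is a stable lattice with a symmetric equivariant pairing $B:M\times M\to\mathbb Z_2(1)$ and isotropic local conditions. No other hypothesis of the Main Theorem is used there.

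Let $\chi=\chi_{\mathfrak d}$. For $v\in S_0$, let $\mathcal L_v$ be the group of cocycles $G_v\to M(\chi)$ whose rational class lies in $L_v$. For $p\mid\mathfrak d$, the rational cohomology vanishes because $\tau_p$ acts as $-1$, and we let $\mathcal L_p$ be the group of all cocycles. Each $\mathcal L_v$ is saturated. Since $H^2(F_v,\mathbb Z_2(1))$ is torsion-free,
$$\int_vu\cup u'=0\qquad(u,u'\in\mathcal L_v).\tag{3.1}$$

A cocycle $z:\Gamma_{\mathfrak d}\to(M/2^k)(\chi)$ is *Selmer at $v$* if its restriction to $G_v$ is the reduction of an element of $\mathcal L_v$. Let $\operatorname{Sel}_k(\mathfrak d)$ be the group of cocycles that are Selmer at $S_0$ and at the primes dividing $\mathfrak d$. Multiplication by $2^j$ identifies $\operatorname{Sel}_{k-j}$ with the kernel of $\operatorname{Sel}_k\to\operatorname{Sel}_j$.

List the primes of $\mathfrak d$ as $p_1,\dots,p_r$ by decreasing norm, breaking ties in a fixed way. By Lemma 2.1, $z$ is determined by its *coordinates* $\big(z(\gamma_i),z(\tau_{p_j})\big)\in(M/2^k)^{n_0+r}$.

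Call $z$ *generating* if its values span $M/2$, and *nonisotropic* if $B(z(g),z(g'))$ is odd for some $g,g'$. Both properties depend only on the coordinates, because the span of the values modulo $2$ is the submodule generated by the coordinates.

Let $J$ be a set of $m$ primes dividing $\mathfrak d$, which we also identify with their indices. Let $S$ consist of $S_0$ and the remaining primes of $\mathfrak d$. Define
$$Z^J(\mathfrak d)=\{\text{cocycles }z:\Gamma_{\mathfrak d}\to(M/2^m)(\chi)\ :\ z\text{ is Selmer at }S,\ z(\tau_p)\equiv0\bmod 16\text{ for }p\in J\}.$$

Call a cochain $G_p\to M$ *small* if it is congruent modulo $2^{m-1}$ to the coboundary of an element of $8M$. The relation in $G_p$ gives $2z(\sigma_p)=(1-\sigma_p)z(\tau_p)$ for the twisted action. So every lift of $z\in Z^J$ is small at each $p\in J$, and $z\bmod 2^{m-1}$ lies in $\operatorname{Sel}_{m-1}$. Since $m\ge4$, we also have
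$$\int_pu\cup u'=0\qquad(u,u'\text{ small}).\tag{3.2}$$

For $z\in Z^J$, choose a cochain $\tilde z:\Gamma_{\mathfrak d}\to M$ lifting $z$, and local lifts $\hat z_v\in\mathcal L_v$ for $v\in S$. Put
$$\Phi(z)=\int\tilde z\cup d\tilde z+\sum_{v\in S}\int_v\hat z_v\cup\tilde z\ \in\mathbb Z/2^{m+2}.$$
This is a version of the Cassels–Tate pairing of $z$ with itself; compare [MS].

**Lemma 3.1.**

(a) $\Phi(z)$ does not depend on the lifts.

(b) If $y\in Z^J$ lifts to $\operatorname{Sel}_{m+2}$, then $\Phi(z+y)=\Phi(z)$.

(c) If $z\equiv0\bmod 2^n$, where $n\le m$ and $2n\ge m+2$, then $\Phi(z)=0$.

*Proof.* (a) Replace $\tilde z$ by $\tilde z+2^mu$. Since $d\tilde z\equiv0\bmod2^m$, the first term changes by
$$2^m\int\tilde z\cup du=-\sum_v\int_v\tilde z\cup2^mu.$$
By (3.2), only $v\in S$ contribute, and these contributions cancel the change in the second term. Changing $\hat z_v$ by $2^mu$ with $u\in\mathcal L_v$ changes $\Phi$ by $2^m\int_vu\cup\hat z_v=0$.

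(b) We can arrange $d\tilde y\equiv0$ and $\tilde y|_{G_v}\equiv\hat y_v$ modulo $2^{m+2}$. By (3.1), the difference is
$$\int\tilde y\cup d\tilde z+\sum_{v\in S}\int_v\tilde y\cup\tilde z.$$
This vanishes by (2.2) and (3.2).

(c) Every lift is divisible by $2^n$. ∎

## 4. Grids of twists

Fix the primes outside $J$, and let $\mathfrak d_0$ be their product. Relabel the primes in $J$ as $\mathbf p=(p_1,\dots,p_m)$, and let $p_j$ vary in a finite set of primes $X_j$. Put $\mathfrak d=\mathfrak d_0p_1\cdots p_m$.

The *type* of $z\in Z^J(\mathfrak d)$ consists of its coordinates, together with the restrictions of $z$ and of each $\chi_{p_j}$ to $G_v$ for all $v\in S$. There are $e^{O(r)}$ types. Fix one, and let $\mathcal Y\subset\prod X_j$ be the set of tuples of distinct primes, not dividing $\mathfrak d_0$, that admit a cocycle $z_{\mathbf p}$ of this type. In this definition the coordinates keep their labels, whatever the relative sizes of the primes. Write $\Phi(\mathbf p)=\Phi(z_{\mathbf p})$.

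For a function $w$ on a product of $m$ finite sets, let $\|w\|_*$ be the infimum of $\sum|c_i|$ over all expressions $w=\sum_ic_i\prod_{j=1}^mw_{ij}$ in which $|w_{ij}|\le1$ and $w_{ij}$ does not depend on the $j$-th variable. This norm is submultiplicative. Applying Cauchy–Schwarz $m$ times gives Gowers's box inequality
$$|\mathbb E\,wg|\le\|w\|_*\|g\|_\square,\qquad \|g\|_\square^{2^m}=\mathbb E_{\mathbf p^0,\mathbf p^1}\prod_{t\in\{0,1\}^m}\mathcal C^{|t|}g(p_1^{t_1},\dots,p_m^{t_m}),\tag{4.1}$$
where $\mathcal C$ is complex conjugation.

**Lemma 4.1.**

(a) $\|1_{\mathcal Y}\|_*\le1$.

(b) Consider the groups of coordinates of $Z^J(\mathfrak d)$ and $\operatorname{Sel}_{m-2}(\mathfrak d)$. Every $1$-bounded function of these groups agrees on $\mathcal Y$ with a function $w$ satisfying $\|w\|_*\le e^{O(r^2)}$.

(c) Let $\prod_j\{p_j^0,p_j^1\}\subset\mathcal Y$ be a cube of $2m$ distinct primes, indexed by $t\in\{0,1\}^m$. Put $s_j=(-1)^{t_j}$ and $s_I=\prod_{j\in I}s_j$. For each $g\in\Gamma$, the function $z_{\mathbf p}(g)$ on the cube is the reduction of an element of $\bigoplus_Is_IM$.

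*Proof.* Let $\mathfrak a$ be the product of all the primes involved. Choose a finite quotient of $\Gamma_{\mathfrak a}$ through which all the actions, characters and cocycles modulo $2^m$ factor. Express each of its elements as a fixed word, without inverses, in the generators of Lemma 2.1.

Take a coordinate vector $\xi$ modulo $2^k$, and let $\xi_j$ be its entry at $p_j$. It prescribes the value $\sum_j1_{p_j=p}\,\xi_j$ at $\tau_p$ for $p\nmid\mathfrak d_0$, and values independent of $\mathbf p$ at the other generators. Extend these values along the chosen words by the cocycle rule. The resulting value at $g$ is a sum of terms
$$\chi_{\mathfrak d}(g')\mu\qquad\text{and}\qquad1_{p_j=p}\,\chi_{\mathfrak d}(g')\,g'\xi_j,\tag{4.2}$$
where $g'$, $\mu$, $j$ and $p$ do not depend on $\mathbf p$. On a cube, $\chi_{\mathfrak d}(g')=\pm s_I$ and $1_{p_j=p}$ is $0$ or $(1\pm s_j)/2$. This proves (c), since there $\xi_j\in16M$.

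Write $\chi_p=1-2x_p$ and expand. Modulo $2^k$, each term in (4.2) is a sum of functions of at most $k$ variables. It is a sum of functions of at most $k-1$ variables if all the $\xi_j$ are even.

The vector $\xi$ comes from a cocycle with given restrictions to $S$ exactly when certain equations hold: the cocycle identities, the prescribed values at the generators, and the prescribed local values. Each equation is a sum of terms (4.2). If an equation $\varphi(\mathbf p)=0$ is a sum of functions that each omit a variable, then its indicator has norm at most $1$, because it is the average of $\lambda(\varphi(\mathbf p))$ over all additive characters $\lambda$. The other conditions defining $\mathcal Y$ involve at most two variables each. This proves (a).

Summing over the permitted local restrictions shows that the condition $\xi\in Z^J$ has norm $e^{O(r)}$ on $\mathcal Y$. The same holds for $\xi\in\operatorname{Sel}_{m-2}$. Indeed, the extra condition at $p_j$ is determined by $\xi_j$, by the action of $\sigma_{p_j}$ on $(M/2^m)(\chi)$, and by the value at $\sigma_{p_j}$. The action is determined by boundedly many functions of at most two variables. The value is a sum of functions of at most $(m-2)+1$ variables.

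A subgroup of the coordinate space has $O(r)$ generators. So the condition that it be contained in $Z^J$, or in $\operatorname{Sel}_{m-2}$, has norm $e^{O(r^2)}$. There are $e^{O(r^2)}$ subgroups, and the Möbius function of the subgroup lattice is $e^{O(r^2)}$. Möbius inversion gives (b). ∎

## 5. The reflection principle

**Proposition 5.1.** Let $\Delta=\prod_{j<m}\{p_j^0,p_j^1\}$, indexed by $t\in\{0,1\}^{m-1}$. Suppose that $\Delta\times\{P_0\}\subset\mathcal Y$ and that these $2m-1$ primes are distinct. Let $\mathfrak a$ be their product with $\mathfrak d_0$. There are a quotient $G$ of $\Gamma_{\mathfrak a}$ of order $O_{M,m}(1)$, a function $f:G\to\mu_4(\mathbb C)$, and an element $c\in\Gamma$, with the following properties.

(i) For every further prime $P$ with $\Delta\times\{P\}\subset\mathcal Y$,
$$\mathbf e\Big(\sum_t(-1)^{|t|}\big(\Phi(t,P)-\Phi(t,P_0)\big)\Big)=f(\sigma_P).$$

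(ii) The element $c$ lies in the normal closure of $\tau_{p_j^0}$ for every $j<m$. Its image in $G$ is central, and $f(cg)=-f(g)$.

### 5.1. The module of the cube

Let $\chi_t$ be the character at the vertex $(t,P_0)$. Let $\Gamma$ act on functions $w:\{0,1\}^{m-1}\to M$ by $(gw)(t)=\chi_t(g)\,g\,w(t)$. Put
$$\mathcal M=\bigoplus_{I\subset\{1,\dots,m-1\}}s_IM.$$
This lattice is stable, because $t\mapsto\chi_t(g)$ has the form $\pm s_I$. For $w=\sum s_Iw_I$, define
$$b(w,w')=2^{1-m}\sum_t(-1)^{|t|}B(w(t),w'(t))=\sum_IB(w_I,w'_{I^c}),$$
$$\beta(w,w')=\sum_{I\not\ni1}B(w_I,w'_{I^c}),\qquad Q(w)=\beta(w,w).$$
Then $b(w,w')=\beta(w,w')+\beta(w',w)$, and both $b$ and $Q$ are equivariant. Cup products of $\mathcal M$-valued cochains use $b$.

Define $a:\Gamma\to\{0,1\}$ by $\chi_{p_1^0}\chi_{p_1^1}=1-2a$. Multiplying both arguments by $s_1$ transposes $\beta$, and multiplying them by any other $s_j$ preserves it. Hence
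$$\beta(gw,gw')\equiv\beta(w,w')+a(g)b(w,w')\pmod2.\tag{5.1}$$
Pairing the terms indexed by $I$ and $I^c\setminus\{1\}$ also gives
$$\beta(s_1w,w)\equiv0\pmod 2.\tag{5.2}$$

By Fourier inversion, the functions with values in $2^{m-1}M$ lie in $\mathcal M$. Their image in $\mathcal M/2$ is $\mathcal N=\nu\cdot(M/2)$, where $\nu=\prod_{j<m}(1+s_j)$. Modulo $2$,
$$b(\nu\mu,w)=B(\mu,w(t)),\qquad\beta(\nu\mu,w)=B\big(\mu,\tfrac12(w(t)-w(t'))\big).\tag{5.3}$$
Here $t$ is any vertex and $t'$ is its neighbour in direction $1$. In particular, $b$, $\beta$ and $Q$ vanish on $\mathcal N$.

### 5.2. Three identities modulo 2

We use simplicial notation. At the argument $(g_1,g_2,g_3)$, put $\pi_i=g_1\cdots g_i$, with $\pi_0=1$. Write $\phi_{ij}=\pi_i\phi(\pi_i^{-1}\pi_j)$ and $h_{ijk}=\pi_ih(\pi_i^{-1}\pi_j,\pi_j^{-1}\pi_k)$. Thus $(d\phi)_{012}=\phi_{01}+\phi_{12}-\phi_{02}$.

For a $1$-cochain $\phi$ and $2$-cocycles $y,h$ with values in $\mathcal M/2$, put
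$$\begin{aligned}
y\circ h&=b(y_{013},h_{123})+b(y_{023},h_{012}),\\
\kappa(y)&=\beta(y_{123},y_{013})+\beta(y_{012},y_{023})+a_{01}Q(y_{123}),\\
\Omega(\phi)&=\beta(\phi_{01},\phi_{12})+a_{01}Q(\phi_{12})+\beta((d\phi)_{012},\phi_{02}).
\end{aligned}$$
These expressions are modelled on Steenrod's cup-$i$ products and the Evens norm. They satisfy
$$d\,[b(\phi_{02},h_{012})]=\phi\cup h+h\cup\phi+d\phi\circ h,\tag{5.4}$$
$$d\,[\beta(y_{012},h_{012})]=\kappa(y+h)+\kappa(y)+\kappa(h)+y\circ h,\tag{5.5}$$
$$d\,\Omega(\phi)=\phi\cup d\phi+\kappa(d\phi).\tag{5.6}$$

*Proof of (5.4).* Since $dh=0$, the left side is $b(\phi_{13}+\phi_{03},h_{123})+b(\phi_{02}+\phi_{03},h_{012})$. Now use $\phi_{13}+\phi_{03}=\phi_{01}+(d\phi)_{013}$ and $\phi_{02}+\phi_{03}=\phi_{23}+(d\phi)_{023}$. This argument works for any symmetric invariant pairing.

*Proof of (5.5).* By (5.1), the left side is the sum of $\beta(y,h)$ over the four faces, plus $a_{01}b(y_{123},h_{123})$. Adding the right side leaves
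$$\beta(y_{123}+y_{013},h_{123}+h_{013})+\beta(y_{012}+y_{023},h_{012}+h_{023}),$$
which is zero because $y$ and $h$ are cocycles.

*Proof of (5.6).* Put $y=d\phi$. The first two terms of $\Omega(\phi)$ have total coboundary
$$\beta(y_{012},\phi_{23})+\beta(\phi_{01},y_{123})+a_{01}\big(Q(y_{123})+b(\phi_{13},y_{123})\big).$$
The third term has coboundary
$$\beta(y_{123},\phi_{01}+y_{013})+\beta(y_{012},\phi_{23}+y_{023})+a_{01}b(y_{123},\phi_{13}).$$
Their sum is the right side of (5.6). ∎

### 5.3. The alternating sum

Lift all the cocycles using one set-theoretic section $M/2^m\to M$ that sends $0$ to $0$. The lifts on $\Delta\times\{P_0\}$ form a cochain $z$, and those on $\Delta\times\{P\}$ form a cochain $z'$. By Lemma 4.1(c), both take values in $\mathcal M$, and $z'=z+2\phi$ with $\phi$ also taking values in $\mathcal M$.

Write $\chi_P\chi_{P_0}=1-2x$ with $x:\Gamma\to\{0,1\}$. The coboundary operator for the twists on the second face is $d-2x\cup$. So we can write
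$$dz=2e,\qquad dz'-2x\cup z'=2e',$$
where $e$ and $e'$ reduce modulo $2$ into $\mathcal N$. Subtracting gives
$$e'=e+d\phi-x\cup z-2x\cup\phi.$$

The local terms in the definition of $\Phi$ are the same at every vertex, because the type is fixed. The alternating sum in (i) is therefore $\int2^mE$, where
$$E=(1-2x_{01})\,b(z'_{01},e'_{123})-z\cup e.$$
We compute $E$ modulo $4$. Modulo $2$, put
$$u=x\cup z,\qquad h=e+u,\qquad y=d\phi.$$
These are cocycles, and $e'=h+y$. Juxtaposition, as in $xz$, denotes the pointwise product. Direct expansion gives, modulo $4$,
$$\begin{aligned}
dx&=2x_{01}x_{12},\\
d(xz)&\equiv-x\cup z-z\cup x+2x_{01}x_{12}z_{02}+2x_{02}e_{012},\\
dQ(z)&\equiv-z\cup z+2b(z_{02},e_{012}).
\end{aligned}\tag{5.7}$$

Substitute for $z'$ and $e'$, and then use the Leibniz rule:
$$\begin{aligned}
E&\equiv z\cup d\phi-z\cup x\cup z+2[z\cup x\cup\phi+\phi\cup e'+(xz)\cup e']\\
&\equiv-z\cup x\cup z+2[h\cup\phi+\phi\cup h+\phi\cup y+(xz)\cup h]+d\big(2(xz)\cup\phi-z\cup\phi\big).
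\end{aligned}\tag{5.8}$$

Put
$$\Theta=b(\phi_{02},h_{012})+\beta(y_{012},h_{012})+\Omega(\phi).$$
Since $\kappa(e)=\kappa(e')=0$, identities (5.4)–(5.6) give, modulo $2$,
$$h\cup\phi+\phi\cup h+\phi\cup y=\kappa(h)+d\Theta=\kappa(u)+u\circ e+d\big(\Theta+\beta(u_{012},e_{012})\big).$$
From (5.7) we get, modulo $4$,
$$d\big((xz)\cup z+x\cup Q(z)\big)\equiv-z\cup x\cup z+2\big[x_{01}x_{12}\big(b(z_{02},z_{23})+Q(z_{23})\big)+u\circ e+(xz)\cup e\big].$$

Insert these two formulas into (5.8). Apart from the displayed coboundaries, what remains is twice
$$x_{01}x_{12}\big(b(z_{12},z_{23})+Q(z_{23})\big)+\kappa(u).$$
Using $x_{02}=x_{01}+x_{12}$ and $z_{13}=z_{12}+z_{23}$ modulo $2$, this expression equals
$$x_{01}\beta(z_{12},z_{23})+a_{01}x_{12}Q(z_{23})=x\cup\theta+d\big((xa)\cup Q(z)\big),$$
where
$$\theta=\Omega(z)=\beta(z_{01},z_{12})+a_{01}Q(z_{12}).$$
By (5.6), $\theta$ is a cocycle modulo $2$. It does not depend on $P$. We have proved
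$$E\equiv2\,x\cup\theta+d\Xi\pmod4,\tag{5.9}$$
where
$$\Xi=-z\cup\phi+(xz)\cup z+x\cup Q(z)+2\big[(xz)\cup\phi+(xa)\cup Q(z)+\beta(u_{012},e_{012})+\Theta\big].$$

### 5.4. The local terms

We integrate cochains modulo $4$ or $2$ using the natural embeddings in $\mathbb Z/2^{m+2}$. At $v\in S$, both $x$ and $\phi$ vanish, so $\Xi$ vanishes. Outside $S$ and the primes of the cube, $\Xi$ is unramified and contributes nothing.

Let $p$ be a prime of the cube, and put $w=\phi(\sigma)$, where $\sigma=\sigma_p$ and $\tau=\tau_p$. On powers of $\tau$, the cochains $z$, $z'$ and $\phi$ take values in $8\mathcal M$. By smallness, the value at $\sigma$ of each lifted cocycle whose twist is ramified at $p$ lies in $8M$. Smallness also shows that $z(\sigma)\bmod2$ lies in $\mathcal N$ when $p\in\{P,P_0\}$.

It follows that $u$, $h$ and $y$ take values in $\mathcal N$ on the pairs occurring in (2.1). In particular, $\phi(\sigma\tau)\in w+\mathcal N$ modulo $2$. Since $y(\sigma,\tau)+y(\tau^{Np},\sigma)=(1+\tau)w$, formula (2.1) gives
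$$\int_p\Xi=-x(\tau)Q(z(\sigma))+2\big[b(w,h_p)+a(\tau)Q(w)+\beta((1+\tau)w,w)\big],$$
where $h_p=h(\sigma,\tau)+h(\tau^{Np},\sigma)\in\mathcal N$. There are three cases.

- **$p\in\{p_j^0,p_j^1\}$ with $j<m$.** Here $x(\tau)=0$, and $w(t)\in4M$ at every vertex ramified at $p$. So $b(w,h_p)=0$ by (5.3). If $j\ne1$, then $a(\tau)=0$ and the last term vanishes by (5.3). If $j=1$, the last two terms add up to $\beta(s_1w,w)$, which vanishes by (5.2). Thus $\int_p\Xi=0$.

- **$p=P_0$.** Here $a(\tau)=0$ and $(1+\tau)w=0$ modulo $2$. The second face is unramified at $p$, so $e'$ vanishes on both pairs, and $h=e'+y$ gives $h_p=0$. Thus $\int_p\Xi$ does not depend on $P$.

- **$p=P$.** The last two terms vanish as before. Now $e$ vanishes on both pairs, so $h_p=z(\sigma)$. Also $w(t)\equiv\frac12z(\sigma)(t)\bmod2M$. By (5.3), $\int_P\Xi$ is a fixed function of $z(\sigma_P)\in\mathcal M$.

### 5.5. Proof of Proposition 5.1

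The class of $\theta$ is locally trivial everywhere. At $v\in S$, the character $a$ vanishes and $z$ takes values in the constant functions, so $\theta=0$. At a prime of the first face, (2.1) gives $\operatorname{inv}_p\theta=a(\tau)Q(z(\sigma))$. If $a(\tau)=1$, the cocycle relation gives $z(\sigma)\equiv s_1z(\sigma)\bmod2$, so this invariant vanishes by (5.2).

The ring of $S_0$-integers is principal. By Poitou–Tate duality, it follows that $\theta=d\eta$ for an $\mathbb F_2$-valued cochain $\eta$ unramified outside $S_0$ and $\mathfrak a$. Adding the characters $\chi_p$, written additively, we arrange that $\eta(\tau_p)=0$ at the primes of the first face. Then
$$\int x\cup\theta=\sum_v\int_vx\cup\eta=\eta(\sigma_P)+\eta(\sigma_{P_0}).$$
Together with (5.9) and §5.4, this proves (i) for a function of the form
$$f(g)=(-1)^{\eta(g)}f_0(z(g)),\qquad f_0:\mathcal M\to\mu_4(\mathbb C).$$

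Let $\Pi$ be the quotient of $\Gamma$ cut out by $M/2^m$, the characters $\chi_t$, and the cocycles on the first face. It has bounded order, and $z$ and $\theta$ factor through it. If $n$ maps trivially to $\Pi$, then $\eta(ng)=\eta(n)+\eta(g)=\eta(gn)$. So $f$ factors through a central extension $G$ of $\Pi$ by a group of order at most $2$, and $G$ is a quotient of $\Gamma_{\mathfrak a}$.

For (ii), we use our standing choice of type, which from now on is **nonisotropic**; this is the only case in which Proposition 5.1 is asserted or applied. Choose $g,g'$ with $B(z(g)(t),z(g')(t))$ odd. Write $\tau_j=\tau_{p_j^0}$, and put
$$c_1=[\tau_1,[\tau_2,\dots,[\tau_{m-2},g]\dots]],\qquad c_2=[\tau_{m-1},g'],\qquad c=[c_1,c_2].$$
Each $\tau_j$ acts on $\mathcal M$ as the scalar $-s_j$. Hence $c_1$ and $c_2$ act trivially and are killed by all quadratic characters, so $c$ is trivial in $\Pi$.

Modulo $2$, the cocycle relation gives $z([\tau_j,g''])=(1+s_j)z(g'')$ for every $g''$. Therefore
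$$\eta(c)=\theta(c_1,c_2)+\theta(c_2,c_1)=b(z(c_1),z(c_2))=b(\nu z(g),z(g'))=1$$
by (5.3). This proves (ii). ∎

## 6. Equidistribution

Let $\mathcal F=\mathcal F(X;R,\delta)$ be the set of squarefree $\mathfrak d$ with $N\mathfrak d\le X$ that have at most $2\log\log X$ prime factors, at least $R$ of which have norm exceeding $X^\delta$.

**Proposition 6.1.** Fix $m\ge4$, $R$, $\delta$, and $J\subset\{1,\dots,R\}$ of size $m$. Let $w(\mathfrak d,z)$ be any $1$-bounded weight determined by the coordinates of $z$ and the groups of coordinates of $Z^J(\mathfrak d)$ and $\operatorname{Sel}_{m-2}(\mathfrak d)$. Then, uniformly in $w$,
$$\sum_{\mathfrak d\in\mathcal F}\ \sum_{\substack{z\in Z^J(\mathfrak d)\\ z\text{ nonisotropic}}}w(\mathfrak d,z)\,\mathbf e(\Phi(z))=o(X).$$

*Proof.* Split the sum according to $\mathfrak d_0$, the nonisotropic type, and dyadic ranges $Y_j/2<Np_j\le Y_j$. Let $X_j$ be the set of all primes of norm at most $Y_j$. We have $X^\delta\le Y_j\le2X$, and the sum of $\prod|X_j|$ over all pieces is at most $X^{1+o(1)}$.

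Each condition on the size or order of the primes involves at most two variables. On the grid, the indicator of $N\mathfrak d\le X$ agrees with a trapezoidal function of $\log N\mathfrak d$ whose support has length $O(\log X)$ and whose slopes are $O(X)$. By Fourier inversion, its $\|\cdot\|_*$-norm is $O(\log X)$. Since $e^{O(r^2)}=X^{o(1)}$, Lemma 4.1(b) and (4.1) reduce us to proving
$$\|1_{\mathcal Y}\,\mathbf e(\Phi)\|_\square\ll X^{-\gamma'}\tag{6.1}$$
for some $\gamma'>0$, uniformly over the pieces.

Regard $\Delta$ as a point of $\prod_{j<m}X_j^2$. Let $f_{\Delta,P_0}$ be the function of Proposition 5.1, or $0$ if its hypotheses fail. Cubes with a repeated prime are negligible, so
$$\|1_{\mathcal Y}\,\mathbf e(\Phi)\|_\square^{2^m}=\mathbb E_{P_0}\mathbb E_{\Delta,P}\,1_{\Delta\times\{P\}\subset\mathcal Y}\,f_{\Delta,P_0}(\sigma_P)+O(X^{-\delta/2}).$$
By Lemma 4.1(a), the indicator has $\|\cdot\|_*$-norm at most $1$ on $X_1^2\times\dots\times X_{m-1}^2\times X_m$. Apply (4.1) again. The $2^m$-th power of the absolute value of the inner average is at most
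$$\mathbb E_{\Delta^0,\Delta^1}\Big|\mathbb E_P\prod_{\omega\in\{0,1\}^{m-1}}\mathcal C^{|\omega|}f_{\Delta^\omega,P_0}(\sigma_P)\Big|^2,$$
where $\Delta^\omega$ takes its $j$-th pair from $\Delta^{\omega_j}$.

We may assume that the primes in $\Delta^0$, $\Delta^1$ and $P_0$ are distinct, and that no factor is zero. Let $c$ be the element attached to $\Delta^0$. If $\omega_j=1$, the group attached to $\Delta^\omega$ is unramified at the $j$-th pair of $\Delta^0$, so $c$ is trivial in it. Thus $c$ is central in the combined quotient, which has bounded order, and it changes the sign of the product.

Apply Lemma 2.2, letting the first prime of $\Delta^0$ vary while the others stay fixed. Outside a proportion $O(X^{-\delta/3})$ of its values, the average over $P$ is $O(X^{-\gamma}\log X)$. This proves (6.1). ∎

## 7. Proof of the Main Theorem

### 7.1. Choosing the lattice

Let $n=\dim V$. Fix $R$. By the Turán–Kubilius inequality, the upper density of the squarefree ideals outside $\mathcal F(X;R,\delta)$ tends to $0$ with $\delta$.

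Suppose that $\mathfrak d\in\mathcal F$ has a Selmer class that comes from no proper subrepresentation. Represent it by a cocycle $z$. The differences $z(\tau_{p_i})-z(\tau_{p_j})$ with $i,j\le R$ span a $\mathbb Z_2$-module $\Lambda$ of rank at most $n$. So at least $16^{-n}R$ of these values are congruent to each other modulo $16\Lambda$.

Adding the coboundary of $\mu\in V$ shifts every $z(\tau_{p_i})$ by $-2\mu$. We may therefore assume that one of the congruent values is $0$. The values of $z$ then span a stable lattice $M\supset\Lambda$, which has full rank by hypothesis.

The image of $\mathbb Z_2[G_F]$ in $\operatorname{End}V$ is an order in a semisimple algebra. By the Jordan–Zassenhaus theorem, there are only finitely many stable lattices up to $\operatorname{Aut}_{G_F}(V)$, and this group preserves the local conditions. We may thus fix $M$. Scale $B$ so that it is integral on $M$ and nonzero modulo $2$. Every generating cocycle is then nonisotropic.

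Let $\mathcal B\subset\mathcal F$ be the set of $\mathfrak d$ that admit a generating $M(\chi_{\mathfrak d})$-valued Selmer cocycle with $z(\tau_{p_i})\in16M$ for at least $16^{-n}R$ indices $i\le R$. It suffices to prove the following.

**Claim.** Given $\epsilon>0$, for all sufficiently large $R$ and every $\delta$, we have $|\mathcal B|\le O(\epsilon X)+o(X)$, with implied constant independent of $\epsilon$, $R$ and $\delta$.

Let $W_k(\mathfrak d)$ be the image of $\operatorname{Sel}_k(\mathfrak d)$ in $\operatorname{Sel}_1(\mathfrak d)$. These groups decrease with $k$.

### 7.2. A bound for $W_6$

**Proposition 7.1.** There is a constant $C$, independent of $R\ge8\cdot16^n$, $\delta$ and $T$, such that
$$\#\{\mathfrak d\in\mathcal B:|W_6(\mathfrak d)|>T\}\le CX/T+o(X).$$

*Proof.* Let $M^*=\operatorname{Hom}(M,\mathbb Z_2(1))$, with the annihilators of the $L_v$ as local conditions. We apply §§3–6 to $M\oplus M^*$ with its hyperbolic symmetric pairing, which we also call $B$, taking $m=4$.

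Write $Z^J=U\oplus U^*$. Let $U_0$ and $U_0^*$ be the kernels of reduction modulo $2$. The function $\Phi(z,z^*)$ is biadditive.

*Step 1: $\Phi(z,z^*)=0$ for $z\in U_0$.* Write $\tilde z=2u$ and $d\tilde z^*=2^mh$. On $G_v$, for $v\in S$, write $\tilde z^*=\hat z_v^*+2^mu_v$, so that $h=du_v$ there. Applying (2.2) to $\tilde z^*\cup\tilde z$, and using (3.1) and (3.2), gives
$$\Phi(z,z^*)=2^{m+1}\Big[\int(u\cup h+h\cup u)+\sum_{v\in S}\int_v(u\cup u_v+u_v\cup u)\Big].$$
Modulo $2$, the cochain $u$ is a cocycle that vanishes on $G_p$ for $p\in J$. By (5.4), the first integral is $\sum_{v\in S}\int_vB(u_{02},h_{012})$. The total integrand at $v$ is then the coboundary of $g\mapsto B(u(g),u_v(g))$. So the sum vanishes.

*Step 2: $|U|\asymp|U^*|$ and $|U_0|\asymp|U_0^*|$.* Changing the local conditions at four primes changes orders by bounded factors. So it suffices to compare $\operatorname{Sel}_k$ for $M$ and for $M^*$, with $k=3,4$.

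For $p\mid\mathfrak d$, the group $H^1(G_p,M(\chi))$ is finite and $H^0(G_p,M(\chi))=0$. The local condition in cohomology therefore has order
$$|H^1(G_p,M(\chi))/2^k|=|H^1(G_p,M(\chi))[2^k]|=|H^0(G_p,(M/2^k)(\chi))|.$$
The conditions for $M$ and $M^*$ are orthogonal, so by their orders they are exact annihilators. Thus $p$ contributes the factor $1$ to the Greenberg–Wiles formula for the ratio of the orders of a Selmer group and its dual [NSW, 8.7.9]. The remaining factors, and the numbers of coboundaries, are bounded.

*Step 3: counting.* Let $W^J\subset W_6$ be the image of those elements of $\operatorname{Sel}_6$ for $M$ whose values at the $\tau_p$, $p\in J$, are divisible by $16$. Let $g_J(\mathfrak d)$ be the number of generating elements of $W^J$.

By Step 1 and Lemma 3.1(b), $\Phi(z,\cdot)=0$ whenever $z\bmod2$ lies in $W^J$. For every other $z$, the sum of $\mathbf e(\Phi(z,\cdot))$ over $U^*$ is nonnegative. Hence
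$$g_J(\mathfrak d)\,|U_0|\,|U^*|\le\sum_{z\in U\text{ generating}}\ \sum_{z^*\in U^*}\mathbf e(\Phi(z,z^*)).$$

Suppose $z$ is generating and $(z,z^*)$ is isotropic. The span of the values of $(z,z^*)$ modulo $2$ has dimension at most $n$ and surjects onto $M/2$. It is therefore the graph of a linear map. So there are at most $2^{n^2}|U||U_0^*|$ such pairs.

Divide by $|U||U_0^*|$, sum over $\mathfrak d$, and apply Proposition 6.1 to the other pairs. By Step 2,
$$\sum_{\mathfrak d\in\mathcal F}g_J(\mathfrak d)\le C'X+o(X),$$
with $C'$ independent of $J$, $R$ and $\delta$.

The non-generating elements of $W^J$ form a union of fewer than $2^n$ subspaces, one for each hyperplane of $M/2$. If a generating element exists, enlarge each subspace to a hyperplane avoiding it. This shows that $g_J\ge2^{-2^n}|W^J|\gg|W_6|$.

For $\mathfrak d\in\mathcal B$, a generating element exists for a proportion at least $(16^{-n}/2)^4$ of the sets $J$. Averaging over $J$ and applying Markov's inequality proves the proposition. ∎

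### 7.3. Proof of the Claim

Take $T=C/\epsilon$. Define $j_0=6$ and $j_{i+1}=2j_i+4$. Choose an integer $I\ge\max(1,\epsilon^{-1}\log_2T)$, and let $R\ge16^nj_I$.

If $|W_6|\le T$, the chain $W_6\supset W_7\supset\cdots$ has at most $\log_2T$ strict inclusions. So for each $X$ there is $i<I$ such that at most $\epsilon|\mathcal F|$ ideals satisfy both $|W_6|\le T$ and $W_{j_i}\ne W_{j_{i+1}}$. Put $j=j_i$ and $m=2j+2$. Only finitely many values of $m$ occur. Call $\mathfrak d$ *stable* if $W_j=W_{m+2}$.

For stable $\mathfrak d$ and $j\le k\le m+2$,
$$\text{every element of }\operatorname{Sel}_k\text{ is congruent modulo }2^{k-j+1}\text{ to an element of }\operatorname{Sel}_{m+2}.\tag{7.1}$$
To see this, subtract an element of $\operatorname{Sel}_{m+2}$ with the same reduction modulo $2$, divide by $2$, and repeat.

If $z\in Z^J$ with $|J|=m$, then $z\bmod2^{m-1}$ lies in $\operatorname{Sel}_{m-1}$. By (7.1), it agrees modulo $2^{j+2}$ with an element of $\operatorname{Sel}_{m+2}$. Since $2(j+2)=m+2$, Lemma 3.1 gives
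$$\Phi=0\text{ on }Z^J(\mathfrak d)\text{ whenever }\mathfrak d\text{ is stable.}\tag{7.2}$$

We now select cocycles, using fixed orderings of index sets and of coordinate vectors. For $\mathfrak d\in\mathcal F$ with $|W_6|\le T$:

1. Let $J(\mathfrak d)$ be the first $m$-element subset $J\subset\{1,\dots,R\}$ for which $\operatorname{Sel}_{m-2}(\mathfrak d)$ contains a generating cocycle whose values at the $\tau_p$, $p\in J$, are divisible by $16$.
2. Let $z(\mathfrak d)$ be the first generating element of $Z^{J(\mathfrak d)}(\mathfrak d)$.

Let $\mathcal D$ be the set of $\mathfrak d$ for which both choices exist. The group $\operatorname{Sel}_{m-2}$ determines $|W_6|=|\operatorname{Sel}_6|/|\operatorname{Sel}_5|$. So, for each $J$, this selection is a weight allowed in Proposition 6.1. Consequently
$$\sum_{\mathfrak d\in\mathcal D}\mathbf e\big(\Phi(z(\mathfrak d))\big)=o(X).$$
By (7.2), each stable ideal contributes $1$. There are at most $\epsilon|\mathcal F|$ other terms. Hence $\mathcal D$ contains at most $\epsilon|\mathcal F|+o(X)$ stable ideals.

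Finally, every stable $\mathfrak d\in\mathcal B$ with $|W_6|\le T$ belongs to $\mathcal D$. The first choice exists by the definition of $\mathcal B$, and the second exists by (7.1) with $k=m-2$. Together with Proposition 7.1, this gives
$$|\mathcal B|\le\epsilon X+2\epsilon|\mathcal F|+o(X).$$
This proves the Claim and the Main Theorem. ∎

## 8. Proofs of Theorems 1–3

**Proof of Theorem 2.** The local conditions $H^1_f$ are functorial and compatible with extension of scalars. For de Rham representations they are orthogonal under local duality [BK, §3]. They are therefore isotropic for every equivariant pairing.

Let $V_i$ be the distinct irreducible $\mathbb Q_2$-representations underlying $W$ and $W^*(1)$. Let $n_i$ be the dimension of $H^1_f(F,V_i\otimes\chi)$ over the division algebra $\operatorname{End}_{G_F}(V_i)$, and put
$$V=\bigoplus_iV_i^{\min(n_i,2)}.$$
A tuple of independent classes gives a Selmer class for $V$ that is killed by no nonzero map $V\to V_i$. It therefore comes from no proper subrepresentation.

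There are finitely many possible $V$. By the Main Theorem, for almost all $\chi$, the representation $V$ has no nonzero symmetric equivariant pairing into $\mathbb Q_2(1)$. The same then holds after extending scalars to $\overline{\mathbb Q}_2$.

Over $\overline{\mathbb Q}_2$, the multiplicity of $W$ in $\bigoplus V_i^{n_i}$ is $h(W,\chi)$. So its multiplicity in $V$ is at least $\min(h(W,\chi),2)$, and likewise for $W^*(1)$. In the three cases of the theorem, the representations $W$, $W\oplus W$ and $W\oplus W^*(1)$ respectively have nonzero symmetric pairings. They therefore cannot be summands of $V$. ∎

**Proof of Theorem 1.** The corank equals $\dim H^1_f(F,V_2A\otimes\chi)$ [BK, §3]. By Faltings's theorems, $V_2A$ is semisimple with endomorphism algebra $D\otimes\mathbb Q_2$. Hence
$$V_2A\otimes\overline{\mathbb Q}_2=\bigoplus_\lambda W_\lambda^{\,k},$$
where $\lambda$ runs over the $e$ embeddings of the centre, $[D:\mathbb Q]=ek^2$, and the $W_\lambda$ are distinct irreducible representations.

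The Weil pairing of a polarization is alternating, and its adjoint involution is the Rosati involution. That involution is orthogonal in types I and II, symplectic in type III, and of the second kind in type IV. So $W_\lambda$ falls under case 2, case 1 and case 3 of Theorem 2, respectively. Since $k=1$ in type I and $k=2$ in type II, this proves the corank bounds in types I–III.

In type IV, it remains to show that $h(W_\lambda,\chi)=h(W_\lambda^*(1),\chi)$. The global invariants vanish by weights. So the Euler characteristic formula for Bloch–Kato Selmer groups [FP] reads
$$h(W,\chi)-h(W^*(1),\chi)=\sum_{v\mid2}\dim\big(D_{\mathrm{dR},v}(W\otimes\chi)/\mathrm{Fil}^0\big)-\sum_{v\mid\infty}\dim H^0(F_v,W\otimes\chi).$$
For $W=W_\lambda$, the two sums are the multiplicities of the $\lambda$-th simple module in the scalar extensions of the $D$-modules
$$\operatorname{Lie}(A^\chi)\qquad\text{and}\qquad\bigoplus_{v\mid\infty}H_1\big(A^\chi(\overline{F_v}),\mathbb Q\big)^{G_v}.$$
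Both have $\mathbb Q$-dimension $[F:\mathbb Q]\dim A$. Since $D$ is a division algebra, they are isomorphic, and the difference is $0$.

Finally, $A^\chi(F)\otimes\mathbb Q$ is a $D$-vector space whose $\mathbb Q$-dimension is at most the corank. Since $[D:\mathbb Q]=e$ in type I and $[D:\mathbb Q]=4e$ in type II, the statement about ranks follows. ∎

**Proof of Theorem 3.** Let $\mathbb F_q$ be the constant field, and put $\alpha=q^s$. Suppose that $L(s,\chi)=0$ for a geometrically nontrivial $\chi$. Then $\alpha$ is an eigenvalue of geometric Frobenius on $H^1(U_{\overline{\mathbb F}_q},\chi)$, where $U$ is an affine open subset of the curve on which $\chi$ is unramified. By the functional equation, so is $q/\alpha$. In particular, $\alpha$ is algebraic and a $2$-adic unit.

Let $W$ be the character of $\operatorname{Gal}(\overline{\mathbb F}_q/\mathbb F_q)$ that sends arithmetic Frobenius to $\alpha$. It does not depend on $\chi$. The Hochschild–Serre sequence shows that $H^1(U,W\otimes\chi)$ and $H^1(U,W^*(1)\otimes\chi)$ are both nonzero.

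Since $|\alpha|=\sqrt q$, all local $H^0$ and $H^2$ of these representations vanish. By the local Euler characteristic formula, so do all local $H^1$. Thus $h(W,\chi)$ and $h(W^*(1),\chi)$ are both positive. A character has no nonzero alternating pairing, so Theorem 2 shows that this happens for only $o(X)$ characters of height at most $X$. ∎
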